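# Sets of multiple recurrence and their polynomial images

Claude

*Autonomous unpublished manuscript*

**Abstract.** A set $S\subseteq\mathbb Z$ is a *set of $k$-recurrence* if every set of integers of positive density contains a $(k+1)$-term arithmetic progression with difference in $S\setminus\{0\}$. We construct a set $R$ that is a set of $k$-recurrence for all $k$, whereas for every polynomial $q$ of degree $\geq2$ the set $q(R)$ is not even a set of $1$-recurrence. Moreover, for every such $q$ the integers can be finitely colored so that no nontrivial $3$-term progression with difference in $q(R)$ is monochromatic. This answers questions of Frantzikinakis, Lesigne and Wierdl and of Brown, Graham and Landman. The proof rests on a property of multiple correlation sequences. When such a sequence is conditioned on the values of any number of independent nonlinear polynomial phases, the result is uniformly close to a function of boundedly many characters.

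## 0. Introduction

By *a system* we will mean an invertible measure preserving system $(W,\mathcal B,\mu,T)$ on a standard probability space. For $A\in\mathcal B$ and $k\in\mathbb N$, the corresponding *multiple correlation sequence* is
$$\varphi(n)=\mu\big(A\cap T^{-n}A\cap\dots\cap T^{-kn}A\big),\qquad n\in\mathbb Z. \tag{0.1}$$
A set $S\subseteq\mathbb Z$ is *a set of $k$-recurrence* if for every system and every $A$ with $\mu(A)>0$ one has $\varphi(n)>0$ for some nonzero $n\in S$. It is *a set of multiple recurrence* if this holds for all $k$. By the correspondence principle ([Fu]), the sets of multiple recurrence are exactly the sets to which the difference of the progression in Szemerédi's theorem can be restricted.

We say that $S$ is *a set of topological $k$-recurrence* if every finite coloring of $\mathbb Z$ has a monochromatic progression $m,m+n,\dots,m+kn$ with nonzero $n\in S$. Sets having this property for all $k$ are called *large* in [BGL]. Every set of multiple recurrence is large.

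By the polynomial Szemerédi theorem ([BL]), $q(\mathbb N)$ is a set of multiple recurrence for every nonzero polynomial $q\colon\mathbb Z\to\mathbb Z$ with $q(0)=0$. One may ask whether $\mathbb N$ can be replaced here by an arbitrary set of multiple recurrence. Brown, Graham and Landman asked in [BGL] whether the polynomial images of a large set, and in particular the set of its squares, must be large. Frantzikinakis, Lesigne and Wierdl showed in [FLW1] that the $k$-th powers of a set of $k$-recurrence are good for recurrence of circle rotations, and asked whether they form a set of $1$-recurrence. They also asked whether the squares of a set of multiple recurrence form a set of multiple recurrence (see [FLW2] and the survey [Fr]).

The closest earlier result is due to Griesmer ([Gr]), who constructed a set of $2$-recurrence whose squares do not form a set of $1$-recurrence. This leaves open the questions for sets of $k$-recurrence with $k\geq3$, for sets of multiple recurrence, and for large sets. We answer all of them in the negative, with one set serving for all polynomials (Section 5):

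**Theorem 0.1.** *There exists a set of multiple recurrence $R\subseteq\mathbb N$ such that for every polynomial $q\colon\mathbb Z\to\mathbb Z$ of degree $\geq2$,*

(i) *$q(R)$ is not a set of $1$-recurrence, and*

(ii) *$q(R)$ is not a set of topological $2$-recurrence.*

Thus, with differences restricted to $R$, the theorems of Szemerédi and van der Waerden hold, while the Furstenberg–Sárközy theorem and the polynomial van der Waerden theorem fail.

The set $R$ is assembled from finite pieces provided by the following theorem. Let $\mathbb T=\mathbb R/\mathbb Z$. A *subtorus* of $\mathbb T^r$ is a closed connected subgroup. We call an open set $U\subseteq\mathbb T^r$ *$D$-unavoidable* if it meets every subtorus of codimension $\leq D$.

**Theorem 0.2.** *For any $k\in\mathbb N$ and $\delta>0$ there exist $D=D(k,\delta)\in\mathbb N$ and $c=c(k,\delta)>0$ with the following property. Let $r\in\mathbb N$, let $q_1,\dots,q_r\in\mathbb Q[n]$ have degree $\geq2$ and vanish at $0$, let $1,\alpha_1,\dots,\alpha_r$ be rationally independent real numbers, and put*
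$$\theta(n)=\big(q_1(n)\alpha_1,\dots,q_r(n)\alpha_r\big)\in\mathbb R^r. \tag{0.2}$$
*Let $U\subseteq\mathbb T^r$ be $D$-unavoidable. Then for any ergodic system and any $A$ with $\mu(A)\geq\delta$, the set*
$$\big\{n\in\mathbb Z:\ \theta(n)\bmod\mathbb Z^r\in U,\ \varphi(n)>c\big\}$$
*has bounded gaps.*

The point is that $D$ does not depend on $r$. For $r$ much larger than $D$, there are $D$-unavoidable sets all of whose elements move a fixed subset of $\mathbb T^r$, of measure almost $1/2$, off itself. These are versions of the Hamming balls of Kříž ([Kr]), and the idea of pulling them back by $n\mapsto n^2\alpha$ is Griesmer's. For part (ii) we use other unavoidable sets, adapted from the construction of Alweiss ([A]).

We prove Theorem 0.2 following the approach to correlation sequences taken by Leibman in [L4]. By [HK] and [BHK], up to a null-sequence and a uniformly small error, $\varphi$ comes from a translation $a$ on a nilmanifold $X$. There, $\varphi(n)$ is the integral of a fixed function over the translate of the diagonal of $X^{k+1}$ by $(1,a^n,\dots,a^{kn})$. The idea of [L4] is that these translates fill up the translates of a *normal* subnilmanifold $Z$ of the orbit closure of the diagonal. The correlation sequence is therefore read off a conditional expectation, the function $\Psi$ obtained by integrating over the translates of $Z$.

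We average over all $n$ for which $\theta(n)$ has a prescribed value, and determine the resulting $Z$ (Section 3). Because the $q_l$ are nonlinear, $Z$ is invariant under all "progressions" $(b_0^m,b_1^{m+n},\dots,b_k^{m+kn})$, for certain ergodic translations $b_0,\dots,b_k$. For example, let $T(u,v)=(u+\alpha,v+2u+\alpha)$ on $\mathbb T^r\times\mathbb T^r$. If $n^2\alpha=t$ is prescribed, the points $T^{in}(u,v)$ have the form $(u+iu',v+iv'+i^2t)$ with $u,u',v,v'$ unconstrained. This is an arbitrary progression shifted by a fixed vector. Prescribing $n\alpha$ would instead freeze $u'$.

This invariance implies that *every* value of $\Psi$, and not only its mean, is controlled by Gowers norms. Using the inverse theorem of Green, Tao and Ziegler ([GTZ]), we may then replace $X$ by a factor of bounded dimension (Section 2). It follows that $\Psi$ is almost constant along a subtorus of bounded codimension. Finally, the nilpotent Szemerédi theorem ([L1]) bounds $\Psi$ from below at the identity (Section 4).

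## 1. Nilmanifolds

Here we list the facts about nilmanifolds that will be used; for proofs see [CG], [L2] and [L3].

By $X=G/\Gamma$ we denote a compact nilmanifold, where $G$ is a connected simply connected nilpotent Lie group with Lie algebra $\mathfrak g$ and $\Gamma$ is a lattice in $G$. The normalized Haar measure of a nilmanifold $Y$ is denoted by $\mu_Y$. For $Q\in\mathbb N$ we put $\mathbb Z_Q=\mathbb Z/Q\mathbb Z$ and $X_Q=\mathbb Z_Q\times X$; the group $G$ acts on the second factor.

The $\mathbb Q$-span $\mathfrak g_{\mathbb Q}$ of $\log\Gamma$ is a rational form of $\mathfrak g$. If $v\in\mathfrak g_{\mathbb Q}$, then $\exp(Qv)\in\Gamma$ for some $Q\in\mathbb N$, and $\exp(v)\Gamma\exp(-v)$ is commensurable with $\Gamma$.

The connected Lie subgroups of $G$ are closed, and are exactly the exponentials of the subalgebras of $\mathfrak g$. In particular, an intersection of such subgroups is connected. A connected subgroup $H$ is *rational* if its Lie algebra has a basis in $\mathfrak g_{\mathbb Q}$, or equivalently, if $H\cap\Gamma$ is a lattice in $H$. An orbit $Hg\Gamma$ is closed iff $g^{-1}Hg$ is rational, and then it carries a unique $H$-invariant probability measure.

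Let $N$ be a connected normal rational subgroup of $G$. For $f\in C(X_Q)$ we put $E_Nf(x)=\int_{Nx}f\,d\mu_{Nx}$. This function is continuous, and is the orthogonal projection of $f$ to the $N$-invariant functions in $L^2(X_Q)$. If $Y$ is a compact metric space, $F\in C(Y)$, and $\lambda$ is a probability measure on $X_Q\times Y$ invariant under the action of $N$ on $X_Q$, then
$$\int f\otimes F\,d\lambda=\int E_Nf\otimes F\,d\lambda. \tag{1.1}$$

For a function on $\mathbb Z^d$, $\operatorname{Av}$ stands for the common limit of its averages along all Følner sequences. A sequence $(x_u)_{u\in\mathbb Z^d}$ in a compact space is *well distributed* with respect to a measure $\lambda$ if $\operatorname{Av}_uF(x_u)=\int F\,d\lambda$ for all continuous $F$. When $\lambda$ is not mentioned, it is the Haar measure. A bounded sequence $\zeta$ is *a null-sequence* if $\operatorname{Av}|\zeta|=0$.

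A mapping $g\colon\mathbb R^d\to G$ is *polynomial* if $\log g$ is. *A horizontal character* is a continuous homomorphism $\chi\colon G\to\mathbb R$ with $\chi(\Gamma)\subseteq\mathbb Z$. We will use two theorems on polynomial orbits.

**(A)** ([L3], combined with Weyl's theorem.) The sequence $g(u)\Gamma$, $u\in\mathbb Z^d$, is well distributed in $X$ iff for every nonzero horizontal character $\chi$ the polynomial $\chi\circ g$ has an irrational coefficient other than its constant term.

This condition persists when $u$ is restricted to a coset of $Q\mathbb Z^d$. So it also implies that $(u\bmod Q,\,g(u)\Gamma)$ is well distributed in $\mathbb Z_Q^d\times X$.

**(B)** ([L2], Theorem B.) For any polynomial $g\colon\mathbb R\to G$ and any $j\in\mathbb Z_Q$, the sequence $(j+m,g(m)\Gamma)\in X_Q$, $m\in\mathbb Z$, is well distributed with respect to a convex combination of the Haar measures on finitely many closed orbits of a single connected subgroup of $G$.

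We call $b\in G$ *ergodic* if $\chi(b)\notin\mathbb Q$ for all nonzero horizontal characters $\chi$. Let $T_b(j,x)=(j+1,bx)$ for $(j,x)\in X_Q$. By (A), if $b$ is ergodic then every orbit of $T_b$ is well distributed in $X_Q$.

The next lemma identifies the closure of an orbit from its logarithmic derivative. (Logarithmic derivatives were also used to study orbits of the diagonal in [OQY].)

**Lemma 1.1.** *Let $h\colon\mathbb R^d\to G$ be a polynomial mapping with $h(0)=1_G$ and*
$$h^{-1}dh=\sum_{l=1}^{s}\alpha_l\,d\xi_l,$$
*where $1,\alpha_1,\dots,\alpha_s$ are rationally independent and the $\xi_l\colon\mathbb R^d\to\mathfrak g$ are polynomials with coefficients in $\mathfrak g_{\mathbb Q}$ and $\xi_l(0)=0$. Let $\mathfrak h$ be the Lie algebra generated by the coefficients of all the $\xi_l$, and let $H=\exp\mathfrak h$. Then $H$ is rational and $h$ takes values in $H$. For every $Q$, the sequence $\big(u\bmod Q,\ h(u)(H\cap\Gamma)\big)$, $u\in\mathbb Z^d$, is well distributed in $\mathbb Z_Q^d\times H/(H\cap\Gamma)$.*

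**Proof.** The algebra $\mathfrak h$ is rational by construction. For any $u$, the curve $t\mapsto h(tu)$ starts at $1_G$ and has its logarithmic derivative in $\mathfrak h$, so it stays in $H$.

Let $\chi$ be a nonzero horizontal character of $H/(H\cap\Gamma)$. Its differential $\chi_*\colon\mathfrak h\to\mathbb R$ is a nonzero rational homomorphism of Lie algebras, and
$$\chi(h(u))=\sum_l\alpha_l\,\chi_*(\xi_l(u)).$$
The polynomials $\chi_*\circ\xi_l$ have rational coefficients and vanish at $0$. They are not all zero, since $\chi_*$ cannot vanish on a generating set of $\mathfrak h$. Hence $\chi\circ h$ has an irrational nonconstant coefficient, and (A) applies. ∎

## 2. Factors of bounded dimension

In this section $k\geq2$ is fixed. Let $[M]=\{1,\dots,M\}$, and let $\|\cdot\|_{U^k[M]}$ be the Gowers norm, normalized as in [GTZ].

Let $\Pi_M$ be the set of $(m,n)\in\mathbb Z^2$ with $m,m+n,\dots,m+kn\in[M]$. The generalized von Neumann inequality ([Go]), applied after embedding $[M]$ in a cyclic group of prime order comparable to $M$, gives a constant $C_k$ such that
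$$\Big|\frac1{|\Pi_M|}\sum_{(m,n)\in\Pi_M}\prod_{i=0}^ku_i(m+in)\Big|\leq C_k\min_j\|u_j\|_{U^k[M]} \tag{2.1}$$
for all functions $u_0,\dots,u_k$ on $[M]$ bounded by $1$.

The inverse theorem of [GTZ] reads as follows. *For every $\varepsilon>0$ there are a finite family of nilmanifolds and constants $c_0,C_0>0$, depending only on $k$ and $\varepsilon$, with the following property. If $|u|\leq1$ and $\|u\|_{U^k[M]}\geq\varepsilon$, then*
$$\Big|\frac1M\sum_{m\in[M]}u(m)F(g^my)\Big|\geq c_0$$
*for some nilmanifold $Y=L/\Gamma_L$ of the family, some $g\in L$ and $y\in Y$, and some $C_0$-Lipschitz function $F$ on $Y$ with $|F|\leq1$.*

For $b\in G$ and $f\in C(X_Q)$, put
$$\|f\|_b=\limsup_{M\to\infty}\ \sup_{x\in X_Q}\big\|m\mapsto f(T_b^mx)\big\|_{U^k[M]}.$$

**Lemma 2.1.** *For every $\varepsilon>0$ there exist $D_0\in\mathbb N$ and $c_0>0$, depending only on $k$ and $\varepsilon$, with the following property. Let $X=G/\Gamma$ and $Q$ be arbitrary, let $b\in G$ be ergodic, and let $f\in C(X_Q)$ satisfy $|f|\leq1$ and $\|f\|_b>\varepsilon$. Then $\|E_Nf\|_{L^2}\geq c_0$ for some connected normal rational subgroup $N$ of codimension $\leq D_0$ in $G$.*

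**Proof.** Take $c_0$ from the inverse theorem, and let $D_0$ bound the dimensions of the nilmanifolds appearing there. That theorem gives $M_\nu\to\infty$, points $x_\nu\in X_Q$, and $g_\nu,y_\nu,F_\nu$ such that
$$\Big|\frac1{M_\nu}\sum_{m\in[M_\nu]}f(T_b^mx_\nu)F_\nu(g_\nu^my_\nu)\Big|\geq c_0 .$$
After passing to a subsequence, the nilmanifold $Y=L/\Gamma_L$ is the same for all $\nu$, and $F_\nu$ converges uniformly to some $F$.

Let $\mathcal P\subseteq Y^{\mathbb Z}$ be the set of sequences $(p(m)\Gamma_L)_{m\in\mathbb Z}$, where $p$ is a polynomial sequence in $L$ adapted to the lower central series. These $p$ form a shift-invariant Lie group, in which the $\Gamma_L$-valued ones form a cocompact subgroup ([GTZ], Appendix C). So $\mathcal P$ is compact and shift-invariant, and it contains the sequences $(g_\nu^my_\nu)_m$.

Consider the product of $T_b$ and the shift on $X_Q\times\mathcal P$, and the continuous function $(x,\mathbf y)\mapsto f(x)F(\mathbf y_0)$. A weak limit of the empirical measures of the above orbit segments is an invariant measure for which the integral of this function has modulus $\geq c_0$. Some ergodic component has the same property. By the ergodic theorem, there are $x\in X_Q$ and a polynomial sequence $p$ in $L$ with
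$$\Big|\lim_{M\to\infty}\frac1M\sum_{m\in[M]}f(T_b^mx)F(p(m)\Gamma_L)\Big|\geq c_0. \tag{2.2}$$

Apply (B) to the nilmanifold $X\times Y$. The sequence $(T_b^mx,p(m)\Gamma_L)$ is well distributed with respect to a measure $\lambda$ on $X_Q\times Y$. This measure is invariant under a connected subgroup $K\subseteq G\times L$ and is supported by finitely many closed $K$-orbits. Since $b$ is ergodic, $\lambda$ projects to the Haar measure on $X_Q$. So $K$ projects onto $G$.

Put $N=\{a\in G:(a,1_L)\in K\}$. This group is connected, and it is normal in $G$ because $K$ projects onto $G$. Thus $N$ does not change when $K$ is replaced by a conjugate. Some conjugate of $K$ is rational, so $N$ is rational. Also,
$$\dim N\geq\dim K-\dim L\geq\dim G-D_0 .$$
Finally, by (2.2) and (1.1),
$$c_0\leq\Big|\int f\otimes F\,d\lambda\Big|=\Big|\int E_Nf\otimes F\,d\lambda\Big|\leq\|E_Nf\|_{L^2}.\qquad∎$$

Let $\mathbf b=(b_0,\dots,b_k)\in G^{k+1}$. We call a probability measure on $X_Q^{k+1}$ *$\mathbf b$-invariant* if it is invariant under
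$$T_{b_0}^{m}\times T_{b_1}^{m+n}\times\dots\times T_{b_k}^{m+kn}\qquad\text{for all }m,n\in\mathbb Z.$$
For $f\in C(X_Q)$ we write $f^{\otimes}$ for the function $f\otimes\dots\otimes f$ on $X_Q^{k+1}$.

**Proposition 2.2.** *For every $\varepsilon>0$ there exists $D_1=D_1(k,\varepsilon)\in\mathbb N$ with the following property. Let $X=G/\Gamma$ and $Q$ be arbitrary, let $b_0,\dots,b_k\in G$ be ergodic, and let $f\colon X_Q\to[0,1]$ be continuous. Then there is a connected normal rational subgroup $N$ of codimension $\leq D_1$ in $G$ such that*
$$\Big|\int f^{\otimes}\,d\lambda-\int(E_Nf)^{\otimes}\,d\lambda\Big|\leq\varepsilon$$
*for all $\mathbf b$-invariant measures $\lambda$.*

**Proof.** Let $\lambda$ be $\mathbf b$-invariant, and let $f_0,\dots,f_k\in C(X_Q)$ be bounded by $1$. For every $M$,
$$\int f_0\otimes\dots\otimes f_k\,d\lambda=\int\frac1{|\Pi_M|}\sum_{(m,n)\in\Pi_M}\prod_{i=0}^kf_i\big(T_{b_i}^{m+in}x_i\big)\,d\lambda(x_0,\dots,x_k).$$
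By (2.1), the modulus of this integral is at most $C_k\min_j\|f_j\|_{b_j}$. By telescoping, it therefore suffices to find $N$ such that
$$\|f-E_Nf\|_{b_j}\leq\varepsilon':=\frac{\varepsilon}{(k+1)C_k},\qquad j=0,\dots,k. \tag{2.3}$$

We use the usual energy increment argument. Let $D_0$ and $c_0$ be given by Lemma 2.1 for $\varepsilon'$, and start with $N=G$. If (2.3) fails for some $j$, the lemma gives $N'$ of codimension $\leq D_0$ with $\|E_{N'}(f-E_Nf)\|_{L^2}\geq c_0$. The group $N''=N\cap N'$ is connected, normal and rational, and
$$\|E_{N''}f\|_{L^2}^2-\|E_Nf\|_{L^2}^2=\|E_{N''}(f-E_Nf)\|_{L^2}^2\geq c_0^2 .$$
Replace $N$ by $N''$ and repeat. The process stops after at most $c_0^{-2}$ steps, each of which increases the codimension of $N$ by at most $D_0$. ∎

## 3. Distribution of progressions with a prescribed nonlinear phase

Fix $k\geq2$, and let $q_l$, $\alpha_l$ and $\theta$ be as in Theorem 0.2. Let $\widetilde G/\widetilde\Gamma$ be a nilmanifold of step $\leq k$, let $a\in\widetilde G$, and let $\tilde f\colon\widetilde G/\widetilde\Gamma\to[0,1]$ be continuous. We will study the nilsequence $\psi$ and its correlation sequence $\varphi_0$, defined by
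$$\psi(m)=\tilde f(a^m\widetilde\Gamma),\qquad \varphi_0(n)=\operatorname{Av}_m\prod_{i=0}^k\psi(m+in). \tag{3.1}$$

First we separate the periodic part of the orbit. Let $v=\log a$. Extend $1,\alpha_1,\dots,\alpha_r$ to a rationally independent system $1,\alpha_1,\dots,\alpha_s$ whose $\mathbb Q$-span contains the coordinates of $v$ in a rational basis. Then
$$v=v_0+\sum_{l=1}^s\alpha_lv_l,\qquad v_0,\dots,v_s\in\tilde{\mathfrak g}_{\mathbb Q}.$$
Put
$$h(t)=\exp(tv)\exp(-tv_0),\qquad \xi_l(t)=\int_0^te^{z\operatorname{ad}v_0}v_l\,dz,\quad l=1,\dots,s.$$
The $\xi_l$ are polynomials with rational coefficients that vanish at $0$, and
$$h(t)^{-1}h'(t)=e^{t\operatorname{ad}v_0}(v-v_0)=\sum_{l=1}^s\alpha_l\,\xi_l'(t). \tag{3.2}$$
Let $\mathfrak g$ be the Lie algebra generated by the coefficients of the $\xi_l$, and let $G=\exp\mathfrak g$. This is a rational subgroup of $\widetilde G$ of step $\leq k$, and $h$ takes values in it.

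**Lemma 3.1.** *There are $Q\in\mathbb N$, a subgroup $\Gamma$ of finite index in $G\cap\widetilde\Gamma$, and a continuous function $f\colon X_Q\to[0,1]$, where $X=G/\Gamma$, such that*
$$\psi(m)=f\big(m\bmod Q,\ h(m)\Gamma\big)\ \text{ for all }m\in\mathbb Z,\qquad\int f\,d\mu_{X_Q}=\operatorname{Av}\psi .$$

**Proof.** Choose $Q$ with $\exp(Qv_0)\in\widetilde\Gamma$. The point $x_m=\exp(mv_0)\widetilde\Gamma$ depends only on $m\bmod Q$, and $a^m\widetilde\Gamma=h(m)x_m$. The stabilizer of each $x_j$ in $G$ is commensurable with $G\cap\widetilde\Gamma$. Let $\Gamma$ be the intersection of these $Q$ stabilizers, and put $f(j,g\Gamma)=\tilde f(gx_j)$. This gives the first equality. The second follows from (3.2) and Lemma 1.1. ∎

Now consider the polynomial mapping
$$\mathbf h(m,n)=\big(h(m),h(m+n),\dots,h(m+kn);\ \theta(n)\big)\in G^{k+1}\times\mathbb R^r .$$
Let $e_1,\dots,e_r$ be the standard basis of $\mathbb R^r$. By (3.2), $\mathbf h^{-1}d\mathbf h=\sum_{l=1}^s\alpha_l\,d\Xi_l$, where
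$$\Xi_l(m,n)=\big(\xi_l(m),\xi_l(m+n),\dots,\xi_l(m+kn);\ q_l(n)e_l\big)$$
and the last component is understood to be $0$ for $l>r$.

Let $H=\exp\mathfrak h\subseteq G^{k+1}\times\mathbb R^r$ be the group that Lemma 1.1 associates with $\mathbf h$, and let $\Lambda=H\cap(\Gamma^{k+1}\times\mathbb Z^r)$. Let $\tau\colon H\to\mathbb R^r$ be the projection; it is onto, since every $q_l$ is nonzero. Its kernel $H_0=\exp\mathfrak h_0$ is a connected normal rational subgroup of $H$, which we regard as a subgroup of $G^{k+1}$.

The next proposition is the only place where the assumption $\deg q_l\geq2$ is needed.

**Proposition 3.2.** *The group $H_0$ contains the diagonal of $G^{k+1}$. Moreover, there exist ergodic elements $b_0,\dots,b_k\in G$ such that*
$$\big(b_0^m,b_1^{m+n},\dots,b_k^{m+kn}\big)\in H_0\qquad\text{for all }m,n\in\mathbb Z .$$

**Proof.** The vectors $\Xi_l(m,0)=(\xi_l(m),\dots,\xi_l(m);0)$ lie in $\mathfrak h_0$ and generate the diagonal of $\mathfrak g^{k+1}$. This proves the first assertion.

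For the second, consider the real vector space
$$B=\big\{(\beta_i)_{i=0}^k\in\mathfrak h_0:\ (i\beta_i)_{i=0}^k\in\mathfrak h_0\big\}.$$
(The letter $i$ always denotes the index.) For $l\leq r$ the derivative $q_l'$ is nonconstant, so it has a root $z_l\in\mathbb C$. For $l>r$ put $z_l=0$. For every $j\geq1$ we then have
$$\partial_m^{\,j}\,\Xi_l(0,z_l)=\Big(\big(\xi_l^{(j)}(iz_l)\big)_{i=0}^k;\,0\Big),\qquad
\partial_m^{\,j-1}\partial_n\,\Xi_l(0,z_l)=\Big(\big(i\,\xi_l^{(j)}(iz_l)\big)_{i=0}^k;\,0\Big).$$
Both vectors are complex linear combinations of the coefficients of $\Xi_l$ and have zero last component. So they lie in $\mathfrak h_0\otimes\mathbb C$, and hence
$$\big(\xi_l^{(j)}(iz_l)\big)_{i=0}^k\in B\otimes\mathbb C\qquad\text{for all } l \text{ and all } j\geq1. \tag{3.3}$$

Fix $i$, and let $\chi$ be a horizontal character of $X$ such that $\chi_*(\beta_i)=0$ for all $\beta\in B$. By (3.3), all derivatives of positive order of the polynomial $\chi_*\circ\xi_l$ vanish at the point $iz_l$. This polynomial is therefore constant, and so zero. Thus $\chi_*$ vanishes on the generators of $\mathfrak g$, and $\chi=0$.

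Consequently, for every $i$ and every nonzero $\chi$, the linear functional $\beta\mapsto\chi_*(\beta_i)$ is nonzero on $B$. It takes rational values only on a subset of $B$ of measure zero. Choose $\beta\in B$ outside all these countably many sets, and put $b_i=\exp\beta_i$. Then every $b_i$ is ergodic, and
$$(b_i^{m+in})_{i=0}^k=\exp\big(m(\beta_i)_{i=0}^k+n(i\beta_i)_{i=0}^k\big)\in H_0 .\qquad∎$$

Let $Z=H_0\Gamma^{k+1}/\Gamma^{k+1}$. This is a connected subnilmanifold of $X^{k+1}$ containing the diagonal. For $w=(w_0,\dots,w_k;t)\in H$, let $\lambda_w$ be the image of the Haar measure of $\mathbb Z_Q^2\times Z$ under the mapping
$$\big(j,j',(x_0,\dots,x_k)\big)\longmapsto\big((j+ij',\,w_ix_i)\big)_{i=0}^k\in X_Q^{k+1}.$$
Define
$$\Psi(w)=\int f^{\otimes}\,d\lambda_w,\qquad w\in H .$$
Since $H_0$ is normal in $H$, every element of $H_0\Lambda$ preserves $Z$ and its Haar measure. So $\Psi$ may be regarded as a continuous function on the torus
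$$\widehat{\mathbb T}=H/(H_0\Lambda)=\mathbb R^r/\tau(\Lambda),$$
which is a finite cover of $\mathbb T^r$. It is the conditional expectation of $\varphi_0$ given the position of $\theta(n)$ in $\widehat{\mathbb T}$:

**Lemma 3.3.** *For every $\Phi\in C(\widehat{\mathbb T})$,*
$$\operatorname{Av}_n\Phi(\theta(n))=\int\Phi\,d\mu_{\widehat{\mathbb T}},\qquad \operatorname{Av}_n\Phi(\theta(n))\varphi_0(n)=\int\Phi\Psi\,d\mu_{\widehat{\mathbb T}} .$$

**Proof.** By Lemma 1.1, the sequence $(m\bmod Q,\ n\bmod Q,\ \mathbf h(m,n)\Lambda)$ is well distributed in $\mathbb Z_Q^2\times H/\Lambda$. This gives the first formula. Together with Lemma 3.1, it also gives
$$\operatorname{Av}_{m,n}\Phi(\theta(n))\prod_{i=0}^k\psi(m+in)=\frac1{Q^2}\sum_{j,j'\in\mathbb Z_Q}\int_{H/\Lambda}\Phi(\tau(w))\prod_{i=0}^kf(j+ij',w_i\Gamma)\,d\mu_{H/\Lambda}(w\Lambda).$$
The limit on the left exists along all Følner sequences in $\mathbb Z^2$, so it may be computed by averaging over $m$ first. It therefore equals $\operatorname{Av}_n\Phi(\theta(n))\varphi_0(n)$.

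On the right we integrate first over the fibers $wH_0\Lambda/\Lambda$ of the mapping $H/\Lambda\to\widehat{\mathbb T}$. The projection to $X^{k+1}$ takes the Haar measure of such a fiber to the Haar measure of $(w_0,\dots,w_k)Z$. So the right side equals $\int\Phi\Psi\,d\mu_{\widehat{\mathbb T}}$. ∎

**Proposition 3.4.** *For every $\varepsilon>0$ there is a subtorus $\mathbb S\subseteq\widehat{\mathbb T}$ of codimension $\leq(k+1)D_1(k,\varepsilon)$ such that*
$$|\Psi(t+t')-\Psi(t)|\leq2\varepsilon\qquad\text{for all }t\in\widehat{\mathbb T},\ t'\in\mathbb S .$$

**Proof.** Let $\mathbf b$ be given by Proposition 3.2. Every $\lambda_w$ is invariant under $H_0$, because $H_0$ is normal in $H$. It is also invariant under adding $(m+in)_{i=0}^k$ to the $\mathbb Z_Q$-coordinates. So every $\lambda_w$ is $\mathbf b$-invariant.

Let $N$ be given by Proposition 2.2, and put $\Psi_N(w)=\int(E_Nf)^{\otimes}d\lambda_w$. Then $|\Psi-\Psi_N|\leq\varepsilon$ everywhere on $H$.

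The group $H'=H\cap(N^{k+1}\times\mathbb R^r)$ is connected and rational, and has codimension $\leq(k+1)D_1$ in $H$. Since $E_Nf$ is $N$-invariant, $\Psi_N(w'w)=\Psi_N(w)$ for all $w'\in H'$ and $w\in H$. The subspace $\tau(H')\subseteq\mathbb R^r$ is rational and has codimension $\leq(k+1)D_1$. We take $\mathbb S$ to be its image in $\widehat{\mathbb T}$. ∎

## 4. Multiple recurrence along unavoidable sets

To bound $\Psi(0)$ from below we use the nilpotent Szemerédi theorem ([L1]). It states that if measure preserving transformations $T_0,\dots,T_k$ of a probability space generate a nilpotent group and $\mu(A)>0$, then $\mu\big(\bigcap_iT_i^{-n}A\big)>0$ for some $n\in\mathbb N$. We need a uniform version, which follows by compactness and the averaging argument of Varnavides.

**Lemma 4.1.** *For any $k$ and $\delta>0$ there is $c_1(k,\delta)>0$ such that, whenever $T_0,\dots,T_k$ generate a nilpotent group of step $\leq k$ and $\mu(A)\geq\delta$,*
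$$\liminf_{M\to\infty}\frac1M\sum_{n=1}^M\mu\Big(\bigcap_{i=0}^kT_i^{-n}A\Big)\geq c_1(k,\delta).$$

**Proof.** Let $\mathcal F$ be the free $k$-step nilpotent group on $k+1$ generators. Coding points by their visits to $A$, we may assume that $\mathcal F$ acts by shifts on $\{0,1\}^{\mathcal F}$ and that $A$ is a fixed cylinder.

The invariant probability measures with $\mu(A)\geq\delta$ form a compact set. On this set the function $\mu\mapsto\sum_{n\geq1}2^{-n}\mu\big(\bigcap_iT_i^{-n}A\big)$ is continuous and positive. So there are $M_0$ and $c'>0$, depending only on $k$ and $\delta$, such that in every case $\mu\big(\bigcap_iT_i^{-n}A\big)\geq c'$ for some $n\in[M_0]$.

Apply this to $T_0^m,\dots,T_k^m$, for each $m\in\mathbb N$. We see that the set of $n$ with $\mu\big(\bigcap_iT_i^{-n}A\big)\geq c'$ meets $\{m,2m,\dots,M_0m\}$ for every $m$. Its lower density is therefore at least $M_0^{-2}$. ∎

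**Lemma 4.2.** *In the setting of Section 3, if $\operatorname{Av}\psi\geq2\delta$, then $\Psi(0)\geq\delta^{k+1}c_1(k,\delta)$.*

**Proof.** Choose $y=(y_0,\dots,y_k)\in H_0$ ergodic for the nilmanifold $Z$, and define $T_i(j,x)=(j+i,y_ix)$ on $X_Q$. These transformations generate a nilpotent group of step $\leq k$.

For every $x\in X$ the point $(x,\dots,x)$ lies in $Z$. So the sequence $\big(n\bmod Q,\ y^n(x,\dots,x)\big)$ is well distributed in $\mathbb Z_Q\times Z$. Integrating over $(j,x)\in X_Q$, we get
$$\Psi(0)=\lim_{M\to\infty}\frac1M\sum_{n=1}^M\int\prod_{i=0}^kf\circ T_i^n\,d\mu_{X_Q}.$$
Since $0\leq f\leq1$ and $\int f\geq2\delta$, the set $\{f\geq\delta\}$ has measure $\geq\delta$. It remains to apply Lemma 4.1 to this set. ∎

**Proof of Theorem 0.2.** We may assume that $k\geq2$. Put
$$\varepsilon=\tfrac18(\delta/4)^{k+1}c_1(k,\delta/4),\qquad D=(k+1)D_1(k,\varepsilon),\qquad c=\varepsilon .$$

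We first pass to a nilsystem, as in Section 5 of [L4]. Let $\mathcal Z_k$ be the $k$-th Host–Kra factor of the given ergodic system. By [BHK, Section 4], replacing $1_A$ by $E(1_A|\mathcal Z_k)$ in
$$\varphi(n)=\int\prod_{i=0}^k1_A\circ T^{in}\,d\mu$$
changes $\varphi$ by a null-sequence. By [HK], $\mathcal Z_k$ is an inverse limit of ergodic $k$-step nilsystems. So $E(1_A|\mathcal Z_k)$ can be approximated in $L^1$ by continuous $[0,1]$-valued functions on such nilsystems. An $L^1$-error $\eta$ changes every term of the correlation sequence by at most $(k+1)\eta$.

An ergodic nilsystem is uniquely ergodic, so integrals of continuous functions over it are averages along one orbit. It can also be embedded in a nilsystem of the same step whose group is connected and simply connected ([L2], 1.11), and the function can be extended continuously with values in $[0,1]$. We thus obtain $\psi$ and $\varphi_0$ of the form (3.1), and a null-sequence $\zeta$, such that
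$$\operatorname{Av}\psi\geq\delta/2,\qquad|\varphi(n)-\varphi_0(n)-\zeta(n)|\leq\varepsilon\ \text{ for all }n. \tag{4.1}$$

Let $\widehat{\mathbb T}$, $\Psi$ and $\mathbb S$ be as in Section 3. By Lemma 4.2, $\Psi(0)\geq8\varepsilon$. By Proposition 3.4, $\Psi\geq6\varepsilon$ on $\mathbb S$. The image of $\mathbb S$ in $\mathbb T^r$ is a subtorus of codimension $\leq D$, so it meets $U$. Hence the set of points of $\widehat{\mathbb T}$ that lie over $U$ and satisfy $\Psi>5\varepsilon$ is open and nonempty.

Choose a continuous $\Phi\geq0$ supported in this set, with $\int\Phi=1$. By Lemma 3.3 and (4.1), for any sequence of intervals $I_\nu$ with $|I_\nu|\to\infty$,
$$\lim_{\nu\to\infty}\frac1{|I_\nu|}\sum_{n\in I_\nu}\Phi(\theta(n))=1,\qquad
\liminf_{\nu\to\infty}\frac1{|I_\nu|}\sum_{n\in I_\nu}\Phi(\theta(n))\varphi(n)\geq4\varepsilon .$$
So for large $\nu$ the interval $I_\nu$ contains some $n$ with $\Phi(\theta(n))>0$ and $\varphi(n)>\varepsilon$. The set in the theorem therefore cannot have arbitrarily long gaps. ∎

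We call a set $S\subseteq\mathbb Z\setminus\{0\}$ *$(k,\delta)$-recurrent* if for every system and every $A$ with $\mu(A)\geq\delta$ one has $\varphi(n)>0$ for some $n\in S$. The following facts are standard.

**Lemma 4.3.** *To verify that $S$ is $(k,\delta)$-recurrent it suffices to consider ergodic systems. If $S$ is $(k,\delta)$-recurrent, then so is $mS$ for every $m\in\mathbb N$, and so is some finite subset of $S$.*

**Proof.** If $\mu(A)\geq\delta$, then $A$ has measure $\geq\delta$ in a set of ergodic components of positive measure. Since $S$ is countable, a single $n\in S$ serves a subset of these components of positive measure. This gives the first assertion.

For $mS$, apply the definition to $T^m$.

For the last assertion it suffices to consider the shift on $\{0,1\}^{\mathbb Z}$ and a fixed cylinder $A$. The compact set of invariant measures with $\mu(A)\geq\delta$ is covered by the open sets $\{\mu:\varphi(n)>0\}$, $n\in S$, and we take a finite subcover. ∎

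Since $\theta$ retains the form (0.2) when $n$ is replaced by $mn$, we obtain:

**Corollary 4.4.** *Let $\theta$ be as in Theorem 0.2, let $U$ be $D(k,\delta)$-unavoidable, and let $m\in\mathbb N$. Then the set $\{n\in m\mathbb N:\theta(n)\bmod\mathbb Z^r\in U\}$ has a finite $(k,\delta)$-recurrent subset.*

## 5. Polynomial images of a set of multiple recurrence

Let $\|t\|$ denote the distance from $t$ to the nearest integer. For $D,r\in\mathbb N$ define the open sets
$$U'(D,r)=\Big\{t\in\mathbb T^r:\ \sum_{l=1}^r\big\|t_l-\tfrac12\big\|<D\Big\},$$
$$U''(r)=\Big\{t\in\mathbb T^r:\ \cos^2\pi t_j+\sum_{l\neq j}\sin^2\pi t_l<\tfrac14\ \text{ for some }j\Big\}.$$
The first is modeled on [Kr] and [Gr], and the second on [A].

**Lemma 5.1.** *The set $U'(D,r)$ is $D$-unavoidable, and so is $U''(r)$ if $r\geq10D$. Any open set containing $0$ is $D$-unavoidable, and so is any finite product of $D$-unavoidable sets.*

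**Proof.** Let $P\subseteq\mathbb R^r$ be the tangent space of a subtorus of codimension $\leq D$. It projects onto a coordinate subspace of dimension $\geq r-D$. So $P$ contains a vector with all but at most $D$ coordinates equal to $1/2$, and the image of this vector lies in $U'(D,r)$.

Let $e_j'$ be the orthogonal projection of $e_j$ to $P$. Then $\sum_j|e_j-e_j'|^2=r-\dim P\leq D$, so $|e_j-e_j'|^2\leq D/r$ for some $j$. If $r\geq10D$, then for $t=e_j'/2$ we have
$$\cos^2\pi t_j+\sum_{l\neq j}\sin^2\pi t_l\leq\frac{\pi^2}4|e_j-e_j'|^2\leq\frac{\pi^2}{40}<\frac14 .$$

Every subtorus contains $0$. Finally, a subtorus of codimension $\leq D$ in a product of tori meets each factor in a subgroup of codimension $\leq D$ in that factor. It contains the product of the identity components of these subgroups. ∎

**Proof of Theorem 0.1.** *Construction of $R$.* Let $q_1,q_2,\dots$ now be a list of all polynomials $\mathbb Z\to\mathbb Z$ of degree $\geq2$ that vanish at $0$. For $x\in\mathbb T^r$ put $\sigma(x)=\sum_l\cos2\pi x_l$.

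For $\nu\in\mathbb N$ let $D_\nu=D(\nu,1/\nu)$. By the central limit theorem we can choose $r_\nu\geq10D_\nu$ so that
$$\mu_{\mathbb T^{r_\nu}}\big\{x:|\sigma(x)|\leq2\pi D_\nu\big\}\leq2^{-\nu-1}. \tag{5.1}$$
Put
$$U_\nu'=U'(D_\nu,r_\nu),\qquad U_\nu''=U''(r_\nu),\qquad V_\nu=\Big\{t\in\mathbb T^{r_\nu}:\sum_l\|t_l\|<2^{-\nu-4}\Big\}.$$

By induction on $\nu$ we construct vectors $\alpha^{s,\nu},\beta^{s,\nu}\in\mathbb R^{r_\nu}$, $s=1,\dots,\nu$, and a finite set $R_\nu\subset\mathbb N$. At step $\nu$ we choose the new vectors so that $1$ and the coordinates of all vectors chosen so far are rationally independent. We also take them so small that their $\ell^1$-norms are less than $2^{-\nu}$ and, modulo $1$,
$$q_s(n)\alpha^{s,\nu},\ q_s(n)\beta^{s,\nu}\in V_\nu\qquad\text{for } s\leq\nu,\ n\in R_1\cup\dots\cup R_{\nu-1}. \tag{5.2}$$
Then we consider the integers $n\in\nu!\,\mathbb N$ that satisfy, modulo $1$,
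$$\begin{aligned}
&q_s(n)\alpha^{s,\nu}\in U_\nu',\quad q_s(n)\beta^{s,\nu}\in U_\nu''&&\text{for } s\leq\nu,\\
&q_s(n)\alpha^{s,\kappa},\ q_s(n)\beta^{s,\kappa}\in V_\kappa&&\text{for } s\leq\kappa<\nu .
\end{aligned} \tag{5.3}$$
Each coordinate of each vector occurs in (5.3) with exactly one polynomial. So, by Lemma 5.1, conditions (5.3) say that a sequence of the form (0.2) visits a $D_\nu$-unavoidable set. By Corollary 4.4 there is a finite $(\nu,1/\nu)$-recurrent set $R_\nu$ of such integers.

Put $R=\bigcup_\nu R_\nu$. This set is $(\nu,1/\nu)$-recurrent for every $\nu$, so it is a set of multiple recurrence.

*Reduction to a tail of $R$.* Neither (i) nor (ii) is affected by adding finitely many integers to $q(R)$. Indeed, take $M$ larger than their absolute values. For (i) we multiply the system by the rotation on $\mathbb Z_M$ and replace $A$ by $A\times\{0\}$. For (ii) we refine the coloring by the residues modulo $M$.

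Suppose that $q(0)\neq0$, and let $M>|q(0)|$. The sequence $q(n)\bmod M$ is periodic and $R_\nu\subset\nu!\,\mathbb N$, so $q(n)\equiv q(0)\not\equiv0\pmod M$ for all but finitely many $n\in R$. The residue classes modulo $M$ then give both (i) and (ii).

It remains to prove (i) and (ii) for the set $S=\bigcup_{\nu\geq s}q_s(R_\nu)$, with $s$ fixed. Write $\alpha^\kappa=\alpha^{s,\kappa}$ and $\beta^\kappa=\beta^{s,\kappa}$ for $\kappa\geq s$. By (5.2) and (5.3), if $\nu\geq s$ and $d\in q_s(R_\nu)$, then
$$d\alpha^\nu\in U_\nu',\qquad d\beta^\nu\in U_\nu'',\qquad d\alpha^\kappa,\ d\beta^\kappa\in V_\kappa\ \text{ for all }\kappa\geq s,\ \kappa\neq\nu . \tag{5.4}$$
In particular $d\neq0$, because $0\notin U''_\nu$.

*Proof of (i).* Let $J\geq s$. On the torus $\prod_{\kappa=s}^J\mathbb T^{r_\kappa}$ consider the rotation $T$ by $(\alpha^s,\dots,\alpha^J)$ and the set
$$A=\Big\{(x^s,\dots,x^J):\ |\sigma(x^\kappa)|>2\pi D_\kappa\text{ for all }\kappa,\ \ \prod_{\kappa=s}^J\sigma(x^\kappa)>0\Big\}.$$
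Adding $(\frac12,\dots,\frac12)$ to $x^s$ changes the sign of $\sigma(x^s)$. Together with (5.1), this shows that $A$ has measure at least $\frac12\big(1-\sum_\kappa2^{-\kappa-1}\big)\geq\frac14$.

For any $x\in\mathbb T^{r_\kappa}$,
$$|\sigma(x+t)+\sigma(x)|\leq2\pi D_\kappa\ \text{ if }t\in U_\kappa',\qquad|\sigma(x+t)-\sigma(x)|\leq2\pi D_\kappa\ \text{ if }t\in V_\kappa .$$
Let $d\in q_s(R_\nu)$ with $s\leq\nu\leq J$. By (5.4), applying $T^d$ to a point of $A$ reverses the sign of $\sigma(x^\nu)$ and preserves the signs of all the other $\sigma(x^\kappa)$. Hence $A\cap T^{-d}A=\emptyset$.

Since $J$ is arbitrary, no finite subset of $S$ is $(1,\frac14)$-recurrent. By Lemma 4.3, neither is $S$. So $S$ is not a set of $1$-recurrence.

*Proof of (ii).* Write $e(t)=\exp(2\pi\sqrt{-1}\,t)$ and define
$$\omega(m)=\sum_{\kappa\geq s}\ \sum_{l=1}^{r_\kappa}\big(e(m\beta_l^\kappa)-1\big)\in\mathbb C,\qquad m\in\mathbb Z .$$
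The series converges absolutely, since $\sum_{\kappa,l}|\beta_l^\kappa|<\infty$. Identify $\mathbb C$ with $\mathbb R^2$ and divide $\mathbb R^2/8\mathbb Z^2$ into $256$ half-open squares of side $1/2$. Color each $m\in\mathbb Z$ by the square that contains $\omega(m)$.

Let $m\in\mathbb Z$ and $d\in q_s(R_\nu)$, with $\nu\geq s$. We have
$$\Delta:=\omega(m-d)-2\omega(m)+\omega(m+d)=-4\sum_{\kappa,l}e(m\beta_l^\kappa)\sin^2(\pi d\beta_l^\kappa).$$
By (5.4), for each $\kappa\neq\nu$,
$$\sum_l\sin^2(\pi d\beta_l^\kappa)\leq\pi\sum_l\|d\beta^\kappa_l\|<2^{-\kappa-2},$$
and these bounds add up to at most $1/4$. Let $j$ be an index witnessing $d\beta^\nu\in U_\nu''$. Then
$$\Big|\frac\Delta4+e(m\beta_j^\nu)\Big|\leq\cos^2(\pi d\beta_j^\nu)+\sum_{l\neq j}\sin^2(\pi d\beta_l^\nu)+\frac14<\frac12 .$$
So $2<|\Delta|<6$, and the distance from $\Delta$ to $8\mathbb Z^2$ exceeds $2$.

If $m-d$, $m$ and $m+d$ had the same color, this distance would be at most twice the diameter of a square, that is, $\sqrt2$. Hence no $3$-term progression with difference in $S$ is monochromatic. ∎
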